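# INTEGRAL CONDITIONS IN THE PLANAR CALDERÓN PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi$ be convex and non-decreasing. We prove that planar conductivities whose ellipticity $N$ satisfies $\Phi(N)\in L^1$ are determined by their Cauchy data, up to a change of variables, if and only if $\int^\infty t^{-2}\log\Phi(t)\,dt=\infty$. No separate restriction on the determinant is needed. If the integral converges, a scalar conductivity of this class hides an arbitrary body.

## 1. Introduction

The planar Calderón problem for uniformly elliptic conductivities was solved in [AP] and [ALP1]. Astala, Lassas and Päivärinta [ALP2] then asked how much degeneracy is compatible with uniqueness. Unless the determinant is bounded above and below, their theorems require double exponential integrability for scalar conductivities and triple exponential integrability for matrix ones. Their counterexamples, on the other hand, are subexponential.

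We find the exact threshold by using the idea of Ryazanov, Srebro and Yakubov [RSY], which converts a convex integral constraint into a divergence condition of the Lehto type. Sections 2 and 3 prepare the tools. Sufficiency is proved in Section 4 and necessity in Section 5. Section 6 compares the results with earlier work.

Let $\Omega\subset\mathbb C$ be a bounded simply connected Lipschitz domain. Write $B_R=\{|z|<R\}$ and $\mathbb D=B_1$. Until Section 5 we assume, after a dilation, that $\overline\Omega\subset\mathbb D$. The area element is omitted from integrals.

Let $\sigma$ be a measurable, symmetric, positive definite $2\times2$ matrix function in $\Omega$ with eigenvalues $\lambda_1\ge\lambda_2$. Its **ellipticity** and its **anisotropy** are
$$N_\sigma=\max(\lambda_1,1/\lambda_2),\qquad K_\sigma=\sqrt{\lambda_1/\lambda_2}\ \le\ N_\sigma .\tag{1.1}$$
We call $\sigma$ a **conductivity** if $N_\sigma\in L^1(\Omega)$, and we set $\sigma=I$ outside $\Omega$. It is **scalar** if $K_\sigma=1$ and **uniformly elliptic** if $N_\sigma\in L^\infty$. We consider distributional solutions $u\in W^{1,1}(\Omega)$ of
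$$\operatorname{div}\sigma\nabla u=0\tag{1.2}$$
with finite **energy** $E_\sigma(u)=\int\sigma\nabla u\cdot\nabla u$. Each of them has a conjugate $v\in W^{1,1}(\Omega)$, given by
$$\nabla v=(\sigma\nabla u)^\perp,\qquad (X_1,X_2)^\perp=(-X_2,X_1).\tag{1.3}$$
A function $f=u+iv\in W^{1,1}_{loc}$ satisfying (1.3) is called **$\sigma$-analytic**. With $|Df|=|f_z|+|f_{\bar z}|$, its Jacobian satisfies
$$J_f=\sigma\nabla u\cdot\nabla u,\qquad |Df|^2\le N_\sigma J_f .\tag{1.4}$$

The boundary current of $u$ is the tangential derivative of $v$. We therefore define the **Cauchy data** $\mathcal C_\sigma$ as the set of traces on $\partial\Omega$ of all $\sigma$-analytic $f\in W^{1,1}(\Omega)$ of finite energy. We also use the **Dirichlet-to-Neumann form** of [ALP2],
$$Q_\sigma[h]=\inf\{E_\sigma(u):\ u\in W^{1,1}(\Omega),\ u|_{\partial\Omega}=h\}\in[0,\infty],\qquad h\in H^{1/2}(\partial\Omega).\tag{1.5}$$
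Since $\|\nabla u\|_1^2\le\|N_\sigma\|_1E_\sigma(u)$, the functions with zero trace and finite energy form a Hilbert space, which contains $C_0^\infty$. Hence a finite infimum in (1.5) is attained by a unique function. This function depends linearly on $h$ and solves (1.2).

Conductivities $\sigma$ and $\tilde\sigma$ are **equivalent** if
$$\tilde\sigma=F_*\sigma:=\frac{DF\,\sigma\,DF^T}{J_F}\circ F^{-1}\quad\text{a.e.}\tag{1.6}$$
for a homeomorphism $F$ of $\overline\Omega$ that fixes $\partial\Omega$ pointwise, where $J_F>0$ a.e. and both $F$ and $F^{-1}$ belong to $W^{1,1}$ and preserve null sets.

Throughout, $\Phi:[0,\infty)\to[1,\infty)$ is convex, non-decreasing and non-constant. We denote by $\Sigma_\Phi$ the class of conductivities with $\int_\Omega\Phi(N_\sigma)<\infty$. The decisive condition is
$$\int_1^\infty\log\Phi(t)\,\frac{dt}{t^2}=\infty .\tag{1.7}$$

**Theorem 1.8.** *The following are equivalent:*

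*(a) $\Phi$ satisfies (1.7);*

*(b) any two conductivities in $\Sigma_\Phi$ with the same Cauchy data are equivalent;*

*(c) any two scalar conductivities in $\Sigma_\Phi$ with the same Cauchy data coincide a.e.*

Under (1.7), the form $Q_\sigma$ determines $\sigma$ as well. For this it is enough to impose the constraint on the anisotropy, see Theorem 4.6.

To write (1.3) in complex form, put $\gamma=\sqrt{\det\sigma}$ and
$$\nu=\frac{\sigma_{22}-\sigma_{11}-2i\sigma_{12}}{\sigma_{11}+\sigma_{22}+2\gamma},\qquad \mu=\frac{1-\gamma}{1+\gamma},\qquad L=\partial_{\bar z}-\nu\,\partial_z .\tag{1.9}$$
Then $(1+|\nu|)/(1-|\nu|)=K_\sigma$, and the Beltrami equation $Lf=0$ is the system (1.3) for $\sigma/\gamma$. Thus (1.3) for $\sigma$ reads $\gamma Lu+iLv=0$, that is,
$$Lf=\mu\,L\bar f .\tag{1.10}$$

We use standard facts on quasiconformal mappings from [AIM] and [LV], together with the following two theorems.

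**Theorem 1.11** ([RSY], Sections 1 and 4). *Let $\nu$ be measurable in $\mathbb C$ with $|\nu|<1$ a.e. Suppose that $\Phi\big(\frac{1+|\nu|}{1-|\nu|}\big)\in L^1_{loc}$ and that (1.7) holds. Then $G_{\bar z}=\nu G_z$ has a homeomorphic solution $G\in W^{1,1}_{loc}$ with $G^{-1}\in W^{1,2}_{loc}$. It is differentiable a.e., with $J_G>0$ a.e.*

**Theorem 1.12** ([AP], Sections 1, 4 and 5). *Let $\mu$ be real, measurable and compactly supported, with $\|\mu\|_\infty<1$. For each $k\in\mathbb C$, the equations $f_{\bar z}=\pm\mu\overline{f_z}$ have unique solutions $f_\pm(\cdot,k)\in W^{1,2}_{loc}(\mathbb C)$ such that*
$$f_\pm(z,k)=e^{ikz}\big(1+a_\pm(k)/z+O(z^{-2})\big),\qquad z\to\infty .$$
*For every $z$ they are $C^1$ in $k$, and $f_\pm(z,0)=1$. The functions $u_\pm=\operatorname{Re}f_\pm+i\operatorname{Im}f_\mp$ satisfy*
$$\partial_{\bar k}u_\pm=\pm\tau(k)\,\overline{u_\pm},\qquad \tau=-\tfrac i2\,\overline{(a_+-a_-)} .$$

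## 2. On some consequences of the integral condition

In Sections 2–4 we assume that $\Phi$ satisfies (1.7).

**Lemma 2.1.** *Let $K\ge1$, $J\ge0$ and $g\ge0$ be measurable in a disk, with $\Phi(K)\in L^1$, $J\in L^1$ and $g^2\le KJ$. Then*
$$\liminf_{t\to\infty}\ t\int_{\{g>t\}}g=0 .\tag{2.2}$$

*Proof.* By convexity, $\Psi(s)=(\Phi(s)-\Phi(0))/s$ is non-decreasing. By (1.7) it is unbounded. Put $\ell(t)=\inf\{s\ge1:\Psi(s)\ge t^2\}$. As in [RSY], Section 2, we transfer (1.7) to this inverse function. Fubini's theorem gives
$$\int_1^\infty\frac{dt}{t\,\ell(t)}=\int_1^\infty\frac{dt}{t}\int_{\ell(t)}^\infty\frac{ds}{s^2}=\frac12\int_1^\infty\log^+\Psi(s)\,\frac{ds}{s^2}=\infty .\tag{2.3}$$
Where $K>\ell(t)$ we have $t^2K\le\Phi(K)$. Hence
$$t\int_{\{g>t,\ K>\ell(t)\}}g\ \le\int_{\{g>t\}}\sqrt{\Phi(K)J}\ \to\ 0\qquad\text{as }t\to\infty .$$
The remaining part $a(t)=t\int_{\{g>t,\ K\le\ell(t)\}}g$ is at most $t\,\ell(t)\int_{\{g>t\}}J/g$. Therefore
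$$\int_1^\infty a(t)\,\frac{dt}{t\,\ell(t)}\le\int J<\infty ,$$
and (2.3) forces $\liminf a(t)=0$. ∎

**Lemma 2.4.** *Let $f=u+iv\in W^{1,1}(B_R)$ be smooth up to the boundary near $\partial B_R$. Suppose that $J_f\in L^1(B_R)$ and $|Df|^2\le KJ$, with $K$ and $J$ as in Lemma 2.1. Then*
$$\int_{B_R}J_f=\int_{\partial B_R}u\,dv .$$

*Proof.* Choose $\eta\in C_0^\infty(B_R)$ such that $f$ is smooth near the support of $1-\eta$. Stokes' theorem applies to $(1-\eta)u$. It remains to show that $\int dw\wedge dv=0$ for $w=\eta u$. This integrand is in $L^1$.

Put $g=|Df|$ and $Z_t=\{M|\nabla w|>2t\}$, where $M$ is the Hardy–Littlewood maximal operator. For large $t$, the set $Z_t$ lies in a fixed compact part of $B_R$, and the weak type inequality gives $t|Z_t|\le C\int_{\{g>t\}}g$.

Outside $Z_t$, the function $w$ agrees a.e. with a $Ct$-Lipschitz function $w_t$ compactly supported in $B_R$, cf. [AF]. Approximating $v$ by smooth functions, we get $\int dw_t\wedge dv=0$. Consequently,
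$$\Big|\int_{B_R\setminus Z_t}dw\wedge dv\Big|\le Ct\int_{Z_t}g\le Ct\Big(t|Z_t|+\int_{\{g>t\}}g\Big)\le C't\int_{\{g>t\}}g .$$
Since $|Z_t|\to0$, the claim follows from (2.2). ∎

**Proposition 2.5.** *Let $\sigma$ be a conductivity with $\Phi(K_\sigma)\in L^1(\Omega)$. Then there is a homeomorphism $G$ of $\mathbb C$ as in Theorem 1.11 with $LG=0$ and $G(z)=z+O(1/z)$ at $\infty$. Both $G$ and $G^{-1}$ preserve null sets. Moreover, if $\varphi\in W^{1,1}_{loc}(\mathbb C)$ satisfies*
$$L\varphi=0,\qquad J_\varphi\in L^1_{loc},\qquad\varphi(z)=z+O(1/z),$$
*then $\varphi=G$ a.e.*

*Proof.* The solution in Theorem 1.11 is conformal outside $\overline\Omega$. It therefore extends to a homeomorphism of the sphere, which we normalize by a Möbius transformation.

For Borel sets $E$ we have $\int_EJ_G\le|G(E)|$, see [LV], Lemma III.3.3. By Lemma 2.4, equality holds for $E=B_R$, $R>1$. Applying the inequality to complements in $B_R$, we obtain equality for all $E$. Since $J_G>0$ a.e., the assertion on null sets follows.

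The difference $f=\varphi-G$ solves $Lf=0$. Hence $|Df|^2=K_\sigma J_f$ and
$$0\le J_f=(1-|\nu|^2)|\varphi_z-G_z|^2\le2J_\varphi+2J_G .$$
Lemma 2.4 gives $\int_{B_R}J_f=O(R^{-2})$. Thus $Df=0$ a.e., and $f=0$. ∎

## 3. Connection with the exponential solutions

Call a quasiconformal mapping $\varphi$ of $\mathbb C$ **principal** if it is conformal for $|z|>1$ and $\varphi(z)=z+b/z+\dots$ there. The area theorem and the Koebe bound give
$$|b|\le1,\qquad|\varphi(z)-z|\le3\quad\forall\,z\in\mathbb C .\tag{3.1}$$

**Lemma 3.2.** *Let $\varphi_n$ be principal mappings with $|D\varphi_n|^2\le N_nJ_{\varphi_n}$, where $N_n$ converges in $L^1_{loc}(\mathbb C)$. Then, along a subsequence:*

*(i) $\varphi_n\to\varphi$ a.e., weakly in $W^{1,1}_{loc}$, and locally uniformly for $|z|>1$;*

*(ii) $\psi_n=\varphi_n^{-1}\to\psi$ locally uniformly, and $\psi(\varphi(z))=z$ a.e.;*

*(iii) $J_\varphi\in L^1_{loc}$ and $J_\varphi\ne0$ a.e.;*

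*(iv) for a.e. $z$, we have $\varphi_n(z_n)\to\varphi(z)$ whenever $z_n\to z$.*

*Proof.* By (3.1), for $E\subset B_R$,
$$\Big(\int_E|D\varphi_n|\Big)^2\le|B_{R+3}|\int_EN_n,\qquad\int_{B_R}|D\psi_n|^2\le\int_{B_{R+3}}N_n .$$
The first inequality shows that the $D\varphi_n$ are locally equi-integrable, which gives (i).

Under a homeomorphism, the diameter of the image of a disk is at most the length of the image of any larger concentric circle. Integrating over such circles, we obtain for $r<1$
$$\big(\operatorname{diam}\psi_n(B(w,r))\big)^2\log\frac1r\le2\pi\int_{B(w,1)}|D\psi_n|^2,\qquad \operatorname{diam}\varphi_n(B(z,r))\le\frac1r\int_{B(z,2r)}|D\varphi_n| .$$
The first of these bounds gives (ii). We may assume that $|D\varphi_n|$ converges weakly in $L^1_{loc}$. The second bound then gives (iv) at every Lebesgue point of the weak limit at which $\varphi_n(z)\to\varphi(z)$.

Up to a null set, $\mathbb C$ is a countable union of sets on each of which $\varphi$ and $D\varphi$ agree with a $C^1$ mapping and its differential. By (ii), we may assume that $\varphi$ is injective on this union. For its measurable subsets $E$, the area formula gives $\int_E|J_\varphi|=|\varphi(E)|$. Hence $J_\varphi\in L^1_{loc}$.

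If such an $E$ is bounded and $J_\varphi=0$ on $E$, then $\varphi(E)$ is contained in uniformly bounded open sets $O$ of arbitrarily small area. By Fatou's lemma,
$$|E|\le\liminf|\varphi_n^{-1}(O)|=\liminf\int_OJ_{\psi_n}.$$
By Müller's theorem [Mu], non-negative Jacobians of a sequence bounded in $W^{1,2}_{loc}$ are locally bounded in $L\log L$, hence locally equi-integrable. Thus $|E|=0$. ∎

The next lemma restates the constructions of [AP] in the form needed below.

**Lemma 3.3.** *Let $\sigma$ be uniformly elliptic in $\mathbb C$ and equal to $I$ outside $\mathbb D$. For $k\ne0$ and $|\lambda|=1$ there are principal mappings $\varphi(z,k,\lambda)=z+b(k,\lambda)/z+\dots$ such that $\lambda e^{ik\varphi}$ is $\sigma$-analytic. There are also functions $\delta^\pm(z,k)$, continuous in $z$ and $C^1$ in $k\in\mathbb C$, such that $\delta^\pm(z,0)=0$ and, for $k\neq0$,*
$$\delta^\pm(z,k)\in\{ik\,\varphi(z,k,\lambda):|\lambda|=1\},\tag{3.4}$$
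$$e^{ik\varphi(z,k,1)}=\operatorname{Re}e^{\delta^+(z,k)}+i\operatorname{Im}e^{\delta^-(z,k)},\tag{3.5}$$
$$\partial_{\bar k}\delta^\pm=\pm\tau(k)\,e^{-2i\operatorname{Im}\delta^\pm},\qquad\tau(k)=-\tfrac12\,\overline{k\,(b(k,1)-b(k,i))} .\tag{3.6}$$
*In particular, $|\tau(k)|\le|k|$.*

*Proof.* Let $G$ be the principal solution of $LG=0$. Apply Theorem 1.12 to $\mu\circ G^{-1}$ and compose the resulting functions with $G$, keeping the notation $f_\pm$, $u_\pm$. Put
$$p=\tfrac12(f_++f_-),\qquad q=\tfrac12(f_+-f_-),$$
so that $u_\pm=p\pm\bar q$.

Both $f_+$ and $if_-$ solve (1.10). Hence so does their real linear combination $\lambda p+\bar\lambda q$. By the Stoilow factorization, it equals $H\circ\varphi$ with $H$ entire and $\varphi$ principal. Since $H(w)e^{-ikw}\to\lambda$ at $\infty$, Liouville's theorem gives $H(w)=\lambda e^{ikw}$.

Thus $p+\bar\lambda^2q=e^{ik\varphi}\ne0$ for every $\lambda$, so $|p|\ne|q|$. As $q/p\to0$ at $z=\infty$, we have $|q|<|p|$ everywhere. Put $\alpha=ik\varphi(z,k,1)-\operatorname{Log}(1+q/p)$. Then
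$$ik\,\varphi(z,k,\lambda)=\alpha+\operatorname{Log}(1+\bar\lambda^2q/p),$$
because both sides are continuous logarithms of the same function of $z$, and their difference tends to $0$ at $\infty$. Define
$$\delta^\pm=\alpha+\operatorname{Log}(1\pm\bar q/p).$$
Then $e^{\delta^\pm}=u_\pm$, which gives (3.5). Choosing $\lambda$ with $\bar\lambda^2q=\pm\bar q$ gives (3.4).

The mappings $\varphi(\cdot,k,1)$ form a normal family, and each is determined by $f_+(\cdot,k)$. Hence they depend continuously on $k\ne0$. By (3.1) and (3.4), $\delta^\pm\to0$ as $k\to0$. So $\delta^\pm(z,\cdot)$ is a continuous logarithm of a $C^1$ function. Finally, $a_+-a_-=ik(b(k,1)-b(k,i))$, and (3.6) follows from Theorem 1.12. ∎

An **approximation** of a conductivity $\sigma$ is a sequence of uniformly elliptic $\sigma_n$, equal to $I$ outside $\mathbb D$, such that $\sigma_n\to\sigma$ and $\sigma_n^{-1}\to\sigma^{-1}$ in $L^1(\mathbb D)$. Objects attached to $\sigma_n$ carry the index $n$. Note that $N_{\sigma_n}\to N_\sigma$ in $L^1(\mathbb D)$, and that $\nu_n\to\nu$ and $\mu_n\to\mu$ in measure.

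**Theorem 3.7.** *Let $\sigma_n$ be an approximation of a conductivity $\sigma$ with $\Phi(K_\sigma)\in L^1(\Omega)$, and let $G$ be as in Proposition 2.5. Then, for every $R$,*
$$\sup_{|z|\le R,\ |\lambda|=1}|\varphi_n(z,k,\lambda)-G(z)|\to0\qquad\text{as }\min(n,|k|)\to\infty .$$

*Proof.* Take any $n_j\to\infty$, $k_j\to\infty$ and $|\lambda_j|=1$. Write $\varphi_j$, $L_j$, $\mu_j$, $N_j$ for the corresponding objects, and put $f_j=\lambda_je^{ik_j\varphi_j}$. By (1.4), Lemma 3.2 applies. We pass to its subsequence and show that $\varphi_j\to G$ locally uniformly.

Fix $0<\kappa<1$ and a real $m\in C^1(\overline{\mathbb D})$ with $|m|\le\kappa$. In $\mathbb D$ define
$$\xi_j=\varphi_j+\frac1{ik_j}\operatorname{Log}\Big(1-m\frac{\bar f_j}{f_j}\Big),\qquad\text{so that}\qquad d\xi_j=\frac{df_j-m\,d\bar f_j-\bar f_j\,dm}{ik_j(f_j-m\bar f_j)} .$$
We have $|Df_j|=|k_j||f_j||D\varphi_j|$ and $L_jf_j=\mu_jL_j\bar f_j$. Hence
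$$|D\xi_j|\le\frac{2|D\varphi_j|+|\nabla m|/|k_j|}{1-\kappa},\qquad|L_j\xi_j|\le\frac{|\mu_j-m|\,|D\varphi_j|+|\nabla m|/|k_j|}{1-\kappa}.$$
Thus the $D\xi_j$ are equi-integrable. Also $\xi_j-\varphi_j\to0$ uniformly. It follows that $L_j\xi_j\to L\varphi$ weakly in $L^1(\mathbb D)$.

Now use $|D\varphi_j|^2\le N_jJ_{\varphi_j}$, the bound $\int_{\mathbb D}J_{\varphi_j}\le16\pi$, and the Cauchy–Schwarz inequality. In the limit,
$$\int_{\mathbb D}|L\varphi|\le\frac{4\sqrt\pi}{1-\kappa}\Big(\int_{\mathbb D}|\mu-m|^2N_\sigma\Big)^{1/2}.\tag{3.8}$$
By dominated convergence, (3.8) holds for every measurable real $m$ with $|m|\le\kappa$. Take for $m$ the truncation of $\mu$ at the levels $\pm\kappa$. Then $|\mu-m|\le1-\kappa$, and $m=\mu$ where $|\mu|\le\kappa$. The factor $1-\kappa$ cancels:
$$\int_{\mathbb D}|L\varphi|\le4\sqrt\pi\Big(\int_{\{|\mu|>\kappa\}}N_\sigma\Big)^{1/2}\to0\qquad\text{as }\kappa\to1 .$$

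So $L\varphi=0$ in $\mathbb C$. By Lemma 3.2(iii) and Proposition 2.5, $\varphi=G$ a.e., whence $\psi=G^{-1}$. With $w=\varphi_j(z)$, we conclude that $\varphi_j(z)-G(z)=w-G(\psi_j(w))\to0$ locally uniformly. ∎

## 4. Sufficient conditions for uniqueness

Given $R>1$ and a smooth real function $h$ on $\partial B_R$, let $U$ minimize the $\sigma$-energy among the functions in $W^{1,1}(B_R)$ with trace $h$. Define $\tilde U$, $U_n$, $\tilde U_n$ in the same way for $\tilde\sigma$, $\sigma_n$, $\tilde\sigma_n$. All theorems of this section come from the following lemma.

**Lemma 4.1.** *Let $\sigma,\tilde\sigma$ be conductivities with $\Phi(K_\sigma),\Phi(K_{\tilde\sigma})\in L^1(\Omega)$. Suppose that they have approximations such that*
$$U_n-\tilde U_n\to0\quad\text{in }L^1(B_R\setminus\mathbb D)\qquad\text{for all }R\text{ and }h .\tag{4.2}$$
*Then $\sigma$ and $\tilde\sigma$ are equivalent. If both are scalar, they coincide a.e.*

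*Proof. Step 1: the exterior.* We claim that, for fixed $k\ne0$ and $\lambda$, the difference $\varphi_n-\tilde\varphi_n$ tends to $0$ locally uniformly for $|z|>1$.

Otherwise, along a subsequence, $f_n=\lambda e^{ik\varphi_n}$ and $\tilde f_n=\lambda e^{ik\tilde\varphi_n}$ have different holomorphic limits $f$ and $\tilde f$ there. The function $e^{-ikz}(f-\tilde f)$ is holomorphic at $\infty$ and vanishes at that point. Hence $f-\tilde f$ has a negative winding number on a large circle $|z|=r$.

Take $R=2r$ and $h=\operatorname{Re}f|_{\partial B_R}$. By the maximum principle, $U_n-\operatorname{Re}f_n\to0$ uniformly in $B_R$. By (4.2), the functions $\tilde U_n$, which are harmonic in $1<|z|<R$, converge there to $\operatorname{Re}f$ locally uniformly with their derivatives. Let $\tilde V_n$ be the $\tilde\sigma_n$-conjugate of $\tilde U_n$ with $\tilde V_n(r)=\operatorname{Im}f(r)$. Then
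$$\tilde U_n+i\tilde V_n-\tilde f_n\to f-\tilde f\qquad\text{uniformly on }|z|=r .$$
The functions on the left are $\tilde\sigma_n$-analytic in $B_R$, hence quasiregular. Their winding numbers are therefore non-negative. This contradiction proves the claim.

By (3.6), it follows that $\tau_n-\tilde\tau_n\to0$ pointwise. By Theorem 3.7, $G=\tilde G$ for $|z|>1$. Analytic continuation extends this equality to $\mathbb C\setminus\Omega$.

*Step 2: the change of variables.* Put $F=\tilde G^{-1}\circ G$. This homeomorphism is the identity outside $\Omega$. By Proposition 2.5, $F$ and $F^{-1}$ preserve null sets. Consequently $F$ is differentiable a.e., with $J_F>0$ and $DG=(D\tilde G\circ F)DF$.

For smooth $w$ we have
$$\int_{B_R}|D(w\circ G)|\le\Big(\int_{B_R}K_\sigma\Big)^{1/2}\Big(\int_{G(B_R)}|Dw|^2\Big)^{1/2}.$$
Applying this to differences of mollifications of $\tilde G^{-1}\in W^{1,2}_{loc}$, we get $F\in W^{1,1}_{loc}$. By symmetry, $F^{-1}\in W^{1,1}_{loc}$.

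*Step 3: the interior.* Fix $z$ and one of the signs in $\delta^\pm$, which we omit from the notation. By (3.1) and (3.4), the continuous mapping $-i\tilde\delta_n(\cdot,1)$ differs from the identity by at most $3$. By Brouwer's theorem it is onto. So there are points $z_n$ with
$$\tilde\delta_n(z_n,1)=\delta_n(z,1),\qquad|z_n-z|\le6 .$$
We claim that $z_n\to F(z)$. Pass to any subsequence with $z_n\to z'$, and put
$$d_n(k)=\delta_n(z,k)-\tilde\delta_n(z_n,k).$$
Then $|d_n(k)|\le12|k|$ and, by (3.6),
$$|\partial_{\bar k}d_n|\le2|k|\,|d_n|+|\tau_n-\tilde\tau_n| .$$
By the Cauchy–Pompeiu formula, the $d_n$ are locally equicontinuous. A subsequential limit $d$ satisfies $d(0)=d(1)=0$ and $|\partial_{\bar k}d|\le2|k||d|$ a.e.

In any disk, let $s$ be the Cauchy transform of the bounded function $\partial_{\bar k}d/d$, taken to be $0$ where $d=0$. Then $s$ is continuous and $e^{-s}d$ is holomorphic. Hence $d$ has winding number at least $2$ on every circle $|k|=r>1$ on which it does not vanish. On the other hand, (3.4) and Theorem 3.7 give
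$$\frac{d(k)}{ik}\to G(z)-\tilde G(z')\qquad\text{as }k\to\infty .$$
A non-zero limit would give winding number $1$ on large circles. Thus $z'=F(z)$, as claimed.

*Step 4: conclusion.* Apply Lemma 3.2 to $\varphi_n(\cdot,1,1)$ and $\tilde\varphi_n(\cdot,1,1)$. Denote the limits by $\varphi$ and $\tilde\varphi$, and put $f=e^{i\varphi}$, $\tilde f=e^{i\tilde\varphi}$. Passing to the weak limit in (1.10), we see that $f$ is $\sigma$-analytic and $\tilde f$ is $\tilde\sigma$-analytic. Also $J_{\tilde f}\ne0$ a.e.

Let $z_n^\pm$ be the points of Step 3 for the two signs. By (3.5), with $k=\lambda=1$,
$$\operatorname{Re}f_n(z)=\operatorname{Re}\tilde f_n(z_n^+),\qquad\operatorname{Im}f_n(z)=\operatorname{Im}\tilde f_n(z_n^-).$$
Lemma 3.2(iv) now gives $f=\tilde f\circ F$ a.e. Decomposing $\tilde f$ into $C^1$ pieces as in the proof of Lemma 3.2, and using Step 2, we obtain $Df=(D\tilde f\circ F)DF$ a.e.

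By (1.3) and (1.6), $\tilde f$ is therefore analytic for both $\tilde\sigma$ and $F_*\sigma$. Likewise, $\tilde G$ is analytic for both of these matrices after they are normalized to have determinant $1$. A positive definite symmetric $2\times2$ matrix with determinant $1$ is determined by its value on one non-zero vector. Hence $F_*\sigma=c\,\tilde\sigma$ with a scalar function $c$. Since $\nabla\operatorname{Re}\tilde f\ne0$ a.e., (1.3) gives $c=1$.

If both conductivities are scalar, then $G$, $\tilde G$ and $F$ are the identity. ∎

**Lemma 4.3.** *Every conductivity has an approximation such that $U_n\to U$ in $L^1(B_R)$ for all $R$ and $h$.*

*Proof.* Let $\rho_n$ be radial mollifiers with small supports shrinking to $0$, and put $\sigma_n=(\sigma^{-1}*\rho_n)^{-1}$. The identity $\sigma X\cdot X=\sup_Y(2X\cdot Y-\sigma^{-1}Y\cdot Y)$ gives the Jensen inequality
$$\sigma_n(X*\rho_n)\cdot(X*\rho_n)\le(\sigma X\cdot X)*\rho_n\tag{4.4}$$
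for vector fields $X$. With constant $X$ we get $\sigma_n\le\sigma*\rho_n$. So the $\sigma_n$ are equi-integrable and converge to $\sigma$ a.e. Hence they form an approximation.

The function $U$ is harmonic near $\partial\mathbb D$, so $U*\rho_n=U$ there for large $n$. Use the competitor equal to $U*\rho_n$ in $\mathbb D$ and to $U$ elsewhere. By (4.4), $\limsup E_{\sigma_n}(U_n)\le E_\sigma(U)$.

The Cauchy–Schwarz inequality now shows that the $\nabla U_n$ are equi-integrable. Any weak limit $U'$ of a subsequence in $W^{1,1}(B_R)$ has trace $h$. For bounded fields $Y$,
$$\int(2\nabla U'\cdot Y-\sigma^{-1}Y\cdot Y)=\lim\int(2\nabla U_n\cdot Y-\sigma_n^{-1}Y\cdot Y)\le E_\sigma(U).$$
Taking for $Y$ truncations of $\sigma\nabla U'$, we get $E_\sigma(U')\le E_\sigma(U)$. Thus $U'=U$. ∎

**Theorem 4.5.** *Let (1.7) hold, let $\sigma,\tilde\sigma\in\Sigma_\Phi$, and suppose that $\mathcal C_\sigma=\mathcal C_{\tilde\sigma}$. Then $\sigma$ and $\tilde\sigma$ are equivalent. If both are scalar, they coincide a.e.*

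*Proof.* By Lemmas 4.1 and 4.3, it suffices to show that $U=\tilde U$ outside $\Omega$. Let $V$ and $\tilde V$ be the conjugates of $U$ and $\tilde U$. Replace $U+iV$ inside $\Omega$ by a $\tilde\sigma$-analytic function of finite energy with the same trace. The resulting function $f$ is $\tilde\sigma$-analytic in $B_R$.

The real part of $f-(\tilde U+i\tilde V)$ vanishes on $\partial B_R$. By (1.4) and Lemma 2.4 with $K=N_{\tilde\sigma}$, this difference has zero energy. Hence $\operatorname{Re}f=\tilde U$. ∎

**Theorem 4.6.** *Let (1.7) hold, and let $\sigma,\tilde\sigma$ be conductivities with $\Phi(K_\sigma),\Phi(K_{\tilde\sigma})\in L^1(\Omega)$. If $Q_\sigma=Q_{\tilde\sigma}$, then $\sigma$ and $\tilde\sigma$ are equivalent.*

*Proof.* The restrictions of $U$ and $\tilde U$ to $A=B_R\setminus\overline\Omega$ both minimize
$$I(w)=\int_A|\nabla w|^2+Q_\sigma[w|_{\partial\Omega}]\tag{4.7}$$
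among $w\in H^1(A)$ with trace $h$ on $\partial B_R$. The functional is strictly convex on this class, so $U=\tilde U$ in $A$. Apply Lemmas 4.1 and 4.3. ∎

**Theorem 4.8.** *Theorem 4.6 remains true if the equality $Q_\sigma=Q_{\tilde\sigma}$ is replaced by the following condition: $\sigma$ and $\tilde\sigma$ have approximations, equal to $I$ outside $\Omega$, such that*
$$|Q_{\sigma_n}[g]-Q_{\tilde\sigma_n}[g]|\le\varepsilon_n\|g\|^2_{H^{1/2}(\partial\Omega)}\quad\forall\,g,\qquad\varepsilon_n\to0 .$$

*Proof.* Comparison with a fixed function vanishing in $\mathbb D$ shows that $U_n$ and $\tilde U_n$ are bounded in $H^1(A)$. Let $I_n$ and $\tilde I_n$ be the corresponding quadratic functionals (4.7). By minimality,
$$\int_A|\nabla(U_n-\tilde U_n)|^2\le I_n(\tilde U_n)-I_n(U_n)\le(I_n-\tilde I_n)(\tilde U_n)+(\tilde I_n-I_n)(U_n)\le C\varepsilon_n .$$
This gives (4.2). ∎

**Corollary 4.9.** *Among the conductivities satisfying*
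$$\int_\Omega\exp\frac{pN_\sigma}{\log(e+N_\sigma)}<\infty\qquad\text{for some }p>0,$$
*each of $\mathcal C_\sigma$ and $Q_\sigma$ determines $\sigma$ up to equivalence.*

Indeed, $\exp(pt/\log(e+t))$ is increasing and convex on some ray $[T,\infty)$, and we may continue it by a constant to $[0,T]$.

## 5. Necessary conditions for uniqueness

In this section we choose coordinates so that $\overline{\mathbb D}\subset\Omega$.

**Theorem 5.1.** *Suppose that (1.7) fails, and let $0<\rho<1$. Then there is a scalar $\sigma_0\in\Sigma_\Phi$, equal to $1$ outside $\mathbb D$, such that all conductivities which agree with $\sigma_0$ outside $B_\rho$ have the same Cauchy data.*

The proof rests on two lemmas. The first uses the radial profile from [RSY], Section 5, cf. also [IM].

**Lemma 5.2.** *If (1.7) fails, then for every $\varepsilon>0$ there is a continuous non-increasing function $K:(0,1]\to[1,\infty)$ such that*
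$$\int_0^1\Phi(K(r))\,r\,dr<\infty,\qquad\int_0^1\frac{dr}{rK(r)}<\varepsilon .\tag{5.3}$$

*Proof.* Define $K_0(r)\geq 1$ by $K_0\Phi(K_0)=\Phi(1)/r^2$. As in (2.3),
$$\int_0^1\frac{dr}{rK_0(r)}=\frac12\int_1^\infty\log\frac{s\Phi(s)}{\Phi(1)}\,\frac{ds}{s^2}<\infty .$$
Moreover, $\Phi(K_0)\,r=\Phi(1)/(rK_0)$. By dominated convergence, $K=\max(K_0,M)$ satisfies (5.3) for large $M$. ∎

For a real function $g$ on $\partial\mathbb D$ with Fourier coefficients $g_n$, put $\|g\|^2=2\pi\sum|n||g_n|^2$. This is a Hilbert norm on $H^{1/2}(\partial\mathbb D)$ modulo constants. Let $\sigma^*=\sigma/\det\sigma$. By (1.3), $f$ is $\sigma^*$-analytic if and only if $if$ is $\sigma$-analytic.

**Lemma 5.4.** *Under the hypotheses of Theorem 5.1, there is a scalar $\sigma_0$ in $\mathbb D$ with $\Phi(N_{\sigma_0})\in L^1(\mathbb D)$ and the following property. If a conductivity $\sigma$ in $\mathbb D$ agrees with $\sigma_0$ outside $B_\rho$, then the forms (1.5) of the disk $\mathbb D$ satisfy*
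$$Q_\sigma[g]\le\tfrac12\|g\|^2,\qquad Q_{\sigma^*}[g]\le\tfrac12\|g\|^2\qquad\forall\,g\in H^{1/2}(\partial\mathbb D).\tag{5.5}$$

*Proof.* Tile the hyperbolic disk $\mathbb D$ by successive reflections of a regular right-angled pentagon $P_0$. Colour a tile black or white according to the parity of the number of reflections. Tiles with a common side then have different colours.

Let $d(z)$ be the hyperbolic distance from $z$ to the set of all vertices, divided by its maximum. With $K$ from Lemma 5.2, put
$$\sigma_0=K(d)\ \text{ on black tiles},\qquad\sigma_0=1/K(d)\ \text{ on white tiles}.$$
Thus $N_{\sigma_0}=K(d)$, and $\Phi(K(d))$ is integrable over $P_0$ by (5.3). The Jacobian of any hyperbolic isometry varies on $P_0$ by at most a fixed factor. So the Euclidean means of $\Phi(K(d))$ over the tiles are uniformly bounded, and $\Phi(N_{\sigma_0})\in L^1(\mathbb D)$.

In the rest of the proof, constants depend only on $\rho$. Choose $\rho'<1$ such that $B_{\rho'}$ contains all tiles meeting $B_\rho$, together with their neighbours. Multiply the harmonic extension of $g-g_0$ by a fixed cut-off function and add $g_0$. This gives $W\in H^1(\mathbb D)$ with trace $g$, constant in $B_{\rho'}$, such that $\int|\nabla W|^2\le C\|g\|^2$.

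On each black tile let $u$ be constant, equal to the hyperbolic mean of $W$ over that tile. On a white tile $P$, let $d_1,\dots,d_5$ be the hyperbolic distances to the sides, and let $c_1,\dots,c_5$ be the values of $u$ across these sides. Put
$$u=\sum_jc_j\chi_j,\qquad\chi_j=\frac{1/d_j}{\sum_i1/d_i},\qquad\omega_P=\max_{i,j}|c_i-c_j| .$$
Since $\chi_j\le d_i/(d_i+d_j)$ for $i\ne j$, the hyperbolic gradients satisfy
$$|\nabla\chi_j|\le\sum_{i\ne j}\chi_i\chi_j\Big(\frac1{d_i}+\frac1{d_j}\Big)\le\sum_{i\ne j}\frac2{d_i+d_j}\le\frac Cd .$$
Hence $|\nabla u|\le C\omega_P/d$ on $P$ in the hyperbolic metric. Conformal invariance and polar coordinates at the vertices give
$$\int_P\sigma_0|\nabla u|^2\le C\omega_P^2\int_0^1\frac{dr}{rK(r)}\le C\varepsilon\,\omega_P^2 .$$

Now apply the Poincaré inequality in hyperbolic disks of a fixed radius, each containing a tile and its neighbours. These disks have bounded overlap. Therefore
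$$\sum_{P\text{ white}}\omega_P^2+\int_{\mathbb D}\frac{|u-W|^2}{(1-|z|)^2}\le C\int_{\mathbb D}|\nabla W|^2 .\tag{5.6}$$
Thus $E_{\sigma_0}(u)\le C\varepsilon\|g\|^2$.

The function $u$ is locally Lipschitz away from the vertices. Its gradient is integrable, because its energy is finite and $1/\sigma_0\in L^1$. Hence $u\in W^{1,1}(\mathbb D)$. By (5.6), $u$ has the same trace $g$ as $W$. Finally, $u$ is constant in $B_\rho$, so $E_\sigma(u)=E_{\sigma_0}(u)$.

For small $\varepsilon$ this proves the first inequality in (5.5). Outside $B_\rho$ we have $\sigma^*=1/\sigma_0$, so the second follows by exchanging the colours. ∎

*Proof of Theorem 5.1.* Take $\sigma_0$ from Lemma 5.4, extend it by $1$, and let $\sigma=\sigma_0$ outside $B_\rho$. Let $u_g$ be the minimizer in $\mathbb D$ with trace $g$, and let $v_g$ be its conjugate. If $H$ is smooth in $\overline{\mathbb D}$ with trace $h$, then $H-u_h$ has zero trace and finite energy. Hence, by (5.5),
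$$\Big|\int_{\partial\mathbb D}v_g\,dh\Big|=\Big|\int_{\mathbb D}\sigma\nabla u_g\cdot\nabla H\Big|=\Big|\int_{\mathbb D}\sigma\nabla u_g\cdot\nabla u_h\Big|\le\tfrac12\|g\|\,\|h\| .$$
By duality, the trace $Tg$ of $v_g$ belongs to $H^{1/2}$, and the linear operator $T$ has norm at most $1/2$. Let $S$ be the corresponding operator for $\sigma^*$.

Both $g+iTg$ and $i(h+iSh)$ are traces of $\sigma$-analytic functions of finite energy in $\mathbb D$. So is their sum
$$(g-Sh)+i(h+Tg).$$
The operator $(g,h)\mapsto(g-Sh,\,h+Tg)$ differs from the identity by at most $1/2$ in norm, so it is invertible. Constants are $\sigma$-analytic as well. Therefore *every* complex function in $H^{1/2}(\partial\mathbb D)$ is such a trace.

Consequently, every holomorphic function in $H^1(\Omega\setminus\overline{\mathbb D})$ extends to a $\sigma$-analytic function of finite energy in $\Omega$. Conversely, every $\sigma$-analytic function of finite energy restricts to such a holomorphic function. Thus $\mathcal C_\sigma$ is the set of traces on $\partial\Omega$ of these holomorphic functions, and it does not depend on $\sigma$. ∎

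*Proof of Theorem 1.8.* By Theorem 4.5, (a) implies (b) and (c). Suppose that (a) fails. Choose a constant $c>0$ with $|\{\sigma_0=c\}|=0$, and let $\sigma=c$ in $B_\rho$ and $\sigma=\sigma_0$ elsewhere. Then $\sigma$ and $\sigma_0$ are scalar, belong to $\Sigma_\Phi$, and have the same Cauchy data. They are not equivalent, because (1.6) preserves the values of the determinant and $F^{\pm1}$ preserve null sets. So (b) and (c) both fail. ∎

The condition on the anisotropy in Theorem 4.8 is also exact.

**Theorem 5.7.** *If (1.7) fails, then there is $\sigma\in\Sigma_\Phi$ with $\det\sigma=1$ which is not equivalent to $I$, although $\sigma_n^{\pm1}\to\sigma^{\pm1}$ in $L^1(\Omega)$ for some uniformly elliptic $\sigma_n$ with $Q_{\sigma_n}=Q_I$.*

*Proof.* Take $K$ from Lemma 5.2. In $\mathbb D$, let $\sigma$ have the eigenvalue $K(|z|)$ in the radial direction and $1/K(|z|)$ in the angular direction. Put
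$$g(z)=\frac z{|z|}\exp\Big(-\int_{|z|}^1\frac{dr}{rK(r)}\Big).$$
Outside $\mathbb D$ let $\sigma=I$ and $g(z)=z$. Define $\sigma_n$ and $g_n$ in the same way with $\min(K,n)$ in place of $K$. Then $\sigma_n^{\pm1}\to\sigma^{\pm1}$ in $L^1$. Each $g_n$ is quasiconformal with $(g_n)_*\sigma_n=I$, so $Q_{\sigma_n}=Q_I$.

By (5.3), $g$ maps $\mathbb D\setminus\{0\}$ onto an annulus with positive inner radius. If $F_*\sigma=I$, then $F\circ g^{-1}$ maps this annulus conformally onto $F(\mathbb D)\setminus\{F(0)\}$, which is impossible. ∎

## 6. Historic comments and final remarks

The problem was posed by Calderón [Ca]. In the plane, uniqueness was proved by Nachman [Na] for conductivities with two derivatives and by Brown and Uhlmann [BU] for one derivative. Astala and Päivärinta [AP] treated all uniformly elliptic scalar conductivities. The use of isothermal coordinates for matrix conductivities is due to Sylvester [Sy], see [ALP1] for the measurable case.

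The closest earlier work is [ALP2]. It proves that $Q_\sigma$ determines $\sigma$ in each of the following cases:

1. $\sigma$ is scalar and $\exp\exp(q(\sigma+1/\sigma))\in L^1$ for some $q>0$.
2. $\exp(p(\operatorname{tr}\sigma+\operatorname{tr}\sigma^{-1}))\in L^1$ for some $p>1$, and $\mathcal E(q\det\sigma)\in L^1$ for some $q>0$, where $\mathcal E(t)=\exp\exp\exp(t^{1/2}+t^{-1/2})$.
3. $\det\sigma$ is bounded above and below, and $\exp\mathcal A(\operatorname{tr}\sigma+\operatorname{tr}\sigma^{-1})\in L^1$, where $\mathcal A$ is smooth and increasing, $\int^\infty\mathcal A(t)t^{-2}dt=\infty$ and $t\mathcal A'(t)\to\infty$.

Each of these classes lies in some $\Sigma_\Phi$ with (1.7). In the third case one can take $\Phi(t)=1+\int_T^{\max(t,T)}e^{\mathcal A(s)}ds/s$ with $T$ large. Theorems 4.5 and 4.6 thus remove the iterated exponentials, the bounds on the determinant and the regularity of $\mathcal A$.

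In another direction, Cârstea and Wang [CW] and Nachman, Regev and Tataru [NRT] treat unbounded scalar conductivities with $\log\sigma\in W^{1,2}$. No derivatives of $\sigma$ are used here. The text of the recent preprint [Re], whose title refers to the same borderline, was not available to us, so we make no comparison with it.

Several devices above are borrowed:

- The argument in the variable $k$ in Step 3 of Lemma 4.1 adapts the one in [AP].
- The expression $f-m\bar f$ behind Theorem 3.7 is the classical substitution of the theory of pseudoanalytic functions [Be].
- Compactness of the inverse mappings under integrable dilatation goes back to Iwaniec and Šverák [IS].
- Identities such as Lemma 2.4 are known under more regular Orlicz conditions, see [ISb], [KKMOZ] and [AIM].
- A saddle point of the checkerboard type, at which functions of finite energy can jump, is Zhikov's example of the Lavrentiev phenomenon. For this example and for the approximation of weights by averaging, see [Zh].

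In Lemma 5.4 we distribute such saddle points over a hyperbolic tiling, which makes the forms of $\sigma$ and $\sigma^*$ small simultaneously.

The two kinds of boundary data must be distinguished when (1.7) fails. The electric holograms of [ALP2] are anisotropic, and they share the form $Q_\sigma$ with a body containing a perfect insulator, which lies outside $\Sigma_\Phi$. Theorem 5.1 gives non-uniqueness within $\Sigma_\Phi$, already for scalar conductivities. It concerns the Cauchy data of all solutions of finite energy, and in that example these data do not form the graph of an operator.

For the forms $Q_\sigma$, condition (1.7) on the anisotropy is necessary and sufficient for the stable version of uniqueness, by Theorems 4.8 and 5.7. We do not know whether it is also necessary in Theorem 4.6.
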